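\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\G}{\Gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\vf}{\varphi}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{Classification of trigonometric and elliptic locus configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We classify the irreducible trigonometric and elliptic Schr\"odinger operators of Calogero--Moser type with trivial monodromy in every rank $n\ge2$. The vectors may be complex or collinear, and the poles may be shifted arbitrarily. Apart from reflection arrangements, only the deformed root systems $A_{n,1}$, $A_{n,2}$, $BC(n-1,1)$ and the configurations of type $AG_2$ occur. This describes all generalized Lam\'e operators, and all trigonometric operators with a Baker--Akhiezer function, up to one-dimensional components.
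\end{abstract}

\section{Introduction}

A Sturm--Liouville operator has meromorphic eigenfunctions for all eigenvalues exactly when its potential satisfies the locus conditions of Airault, McKean and Moser \cite{AMM} and of Duistermaat and Gr\"unbaum \cite{DG}. In one dimension there are many trigonometric and elliptic potentials of this kind. They are the soliton and finite-gap potentials, and their poles move under the KdV flows.

The first many-dimensional examples were the Calogero--Moser--Sutherland operators of root systems \cite{OP} with integer multiplicities. Their algebraic integrability and Baker--Akhiezer functions were discovered by Chalykh, Veselov and Styrkas \cite{CV90,VSC}. Chalykh, Feigin and Veselov showed that a Baker--Akhiezer function forces many-dimensional locus conditions \cite{CFV99}, and Chalykh proved the converse in the rational and trigonometric cases \cite{Ch98,Ch08}. The elliptic operators satisfying these conditions are the generalized Lam\'e operators of Chalykh, Etingof and Oblomkov \cite{CEO}.

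Further solutions of the locus conditions were found one at a time. Deformations of $A_n$ and $C_n$ appeared in \cite{CFV98,CFV99}, a planar family in \cite{H}, the series $A_{n,2}$ in \cite{CV01}, and a deformation of $BC_n$ in \cite{CEO}. Fairley and Feigin found the configuration $AG_2$ in unpublished work on the classification of real planar trigonometric configurations (see \cite{FV19}). Bispectrality for such examples was studied in \cite{Ch00,F,FV22,MRV}. Feigin \cite[Section 6]{F} also derived strong geometric restrictions on any configuration admitting a trigonometric Baker--Akhiezer function. Whether the list is complete has remained open; the problem is stated in \cite{CEO} for elliptic potentials, and \cite{Ch08} is a survey. The published classification results known to us prescribe the shape of the configuration, for instance three lines \cite{CFV99} or vectors of type $A$ \cite{CV01}.

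In this paper we solve the problem for trigonometric and elliptic potentials in all ranks $n\ge2$ (Theorem \ref{main}). The trigonometric list above is complete. Besides reflection arrangements, the elliptic list of \cite{CEO} has to be supplemented by two elliptic versions of $AG_2$, which we have not seen in the literature. In particular, the isospectral deformations of the one-dimensional theory have no counterpart for irreducible operators of higher rank. We use periodicity throughout and make no claim about rational potentials.

The main step is the planar case. We replace the complex polar lines by a periodic arrangement of real lines and apply Euler's formula on the torus, following Melchior's approach to the Sylvester--Gallai theorem \cite{Me}. Euler's formula demands many double points, while the locus conditions allow only orthogonal ones. The two bounds turn out to coincide, and the case of equality can be described. For the related link between $\vee$-systems and simplicial arrangements see \cite{BPV}. In higher rank we argue with root strings, in the spirit of \cite{Se}.

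The paper is organized as follows. Section 2 contains the definitions, the examples and the classification theorem. In section 3 we study the locus equations at one intersection point. Section 4 treats real periodic arrangements, and section 5 completes the case of rank two. Higher rank is considered in section 6. In the last section we return to Baker--Akhiezer functions.

\section{Locus conditions and examples}

Let $V$ be a complex vector space with a non-degenerate symmetric bilinear form. We write $\a^2=(\a,\a)$ and $\a^\vee=2\a/\a^2$. We fix an arbitrary basis of $V$ and call the vectors in its rational span \emph{rational}. Their scalar products may be any complex numbers.

Let $\G\subset\C$ be a non-zero discrete subgroup. If $\G$ has rank two (the elliptic case), $\wp_\G$ is the Weierstrass function. If it has rank one (the trigonometric case), we put $\wp_\G(z)=\sum_{\omega\in\G}(z-\omega)^{-2}$, so that $\wp_{\pi i\Z}(z)=\sinh^{-2}z$. Consider the operator
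\begin{equation}\label{L}
L=\Delta-u(x),\qquad u(x)=\sum_{j=1}^r g_j\,\wp_\G\bigl((\a_j,x)-c_j\bigr),
\end{equation}
where $g_j,c_j\in\C$ and the $\a_j$ are rational vectors with $\a_j^2\ne0$. Rationality is the usual lattice assumption of \cite{CV01,CEO,F}. The $\a_j$ may be proportional to each other.

\begin{definition}[\cite{CFV99,CEO}]
The potential $u$ satisfies the \emph{locus conditions} if for each of its polar hyperplanes $H=\{(\a,x)=c\}$ there is an integer $m_H\ge1$ such that, near a generic point of $H$,
\[
u(x)=\frac{m_H(m_H+1)\a^2}{((\a,x)-c)^2}+O(1),\qquad
u(x)-u(s_Hx)=O\bigl(((\a,x)-c)^{2m_H}\bigr).
\]
Here $s_H$ is the orthogonal reflection in $H$. The polar hyperplanes with the multiplicities $m_H$ then form a \emph{locus configuration}.
\end{definition}

The configuration determines $u$ up to a constant. Its \emph{directions} are the normals up to proportionality, and its \emph{rank} is the dimension of their span. It is \emph{irreducible} if the directions cannot be divided into two non-empty mutually orthogonal sets. The locus conditions hold if and only if they hold for each irreducible component. Components of rank one belong to the one-dimensional theory \cite{AMM,DG}.

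By a \emph{plane} we mean a subspace $\pi$ spanned by two directions. The hyperplanes with normals in $\pi$ define a configuration of lines in the dual space $\pi^*$. Their intersection points are the \emph{vertices}, and the \emph{degree} of a vertex is the number of lines through it. Let these lines have normals $\a_j$ and multiplicities $m_j$. Put $M_j=m_j(m_j+1)$, and let $[\,\cdot,\cdot\,]$ be a determinant on $\pi$. The \emph{vertex equations} are
\begin{equation}\label{V}
\sum_{j\ne i}\frac{M_j\,\a_j^2\,(\a_i,\a_j)^{2s-1}}{[\a_i,\a_j]^{2s+1}}=0
\qquad\text{for all $i$ and } s=1,\dots,m_i .
\end{equation}

\begin{prop}[cf. \cite{CFV99}]\label{local}
A locus configuration satisfies \eqref{V} at every vertex. Conversely, suppose that the poles of $u$ have the required leading terms, that \eqref{V} holds at every vertex, and that each family of parallel hyperplanes is symmetric about each of its members. Then the locus conditions hold.
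\end{prop}

\begin{proof}
Let $H$ have normal $\a$. Restrict to $H$ the derivative $\partial_\a^{2s-1}$ of those terms of $u$ whose normals lie in a plane $\pi\ni\a$ and are not proportional to $\a$. We get a function of one variable. Its principal part at a vertex is a single term of order $2s+1$, with coefficient proportional to \eqref{V}. Different planes give poles along different hyperplanes of $H$, so \eqref{V} is necessary.

If \eqref{V} holds, this function is the derivative of a bounded entire function, so it vanishes. The terms with normals proportional to $\a$ are symmetric about $H$ by assumption.
\end{proof}

We now list the examples. In each of them $\G$ is any non-zero discrete subgroup of $\C$, and $\langle k\rangle=\max(k,-1-k)$. Only the linear relations and scalar products of the normals matter. Rescaling the normals together with $\G$ multiplies all scalar products by a common factor, which we do freely.

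\medskip\noindent\textbf{Reflection configurations.} These are the configurations preserved, with multiplicities, by all their reflections $s_H$. They are described explicitly in Remark \ref{refl}.

\medskip\noindent\textbf{Configurations $A_{n,1}(k)$ and $A_{n,2}(k)$.} Let $e_1,\dots,e_{n+1}$ be orthogonal vectors with squares
\[
(1,\dots,1,k)\qquad\text{or}\qquad(1,\dots,1,k,-1-k)
\]
respectively, where $k\ne0,-1$ is an integer. For $A_{2,2}(k)$ any complex $k\ne0,-1$ is allowed. The hyperplanes are $(e_i-e_j,x)\in\G$. The multiplicity is $\langle k\rangle$ if both indices belong to the initial block of ones, and it is $1$ otherwise.

\medskip\noindent\textbf{Configurations $BC(n-1,1)$.} Let $e_1,\dots,e_n$ be orthogonal with squares $(1,\dots,1,k)$, where $k\in\Q$, $|k|>1$, and $k\in\Z$ if $n\ge3$. For each $\eta\in\frac12\G/\G$ let $l_\eta,m_\eta\ge0$ be integers with
\[
2l_\eta+1=|k|(2m_\eta+1).
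\]
The hyperplanes and multiplicities are as follows, where $i\ne j$ and $i,j<n$:
\begin{align*}
(e_i\pm e_j,x)\in\G&:\ \langle k\rangle, & (e_i,x)\in\eta+\G&:\ l_\eta,\\
(e_i\pm e_n,x)\in\G&:\ 1, & (e_n,x)\in\eta+\G&:\ m_\eta .
\end{align*}
Hyperplanes of multiplicity zero are omitted. If $l_\eta=l$ and $m_\eta=m$ for all $\eta$, this is the system $C_n(l,m)$, with either sign of $k$.

\medskip\noindent\textbf{Configurations $AG_2$.} Let $m\ge1$, and let $\G_1$ be a group with $\G\subsetneq\G_1\subset\frac12\G$. For the long roots $\a$ and the short roots $\b$ of $G_2$ take
\[
(\a,x)\in\G:\ m,\qquad (\b,x)\in\G:\ 3m+1,\qquad (\b,x)\in\G_1\setminus\G:\ 1 .
\]
In the trigonometric case this is the configuration of \cite{FV19}. In the elliptic case the index of $\G$ in $\G_1$ can be $2$ or $4$.

\begin{theorem}\label{main}
All these configurations are locus configurations. Every irreducible trigonometric or elliptic locus configuration of rank $n\ge2$ is a translate of one of them.
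\end{theorem}

\section{Locus equations at a vertex}

Parts (a) and (b) of the next lemma are known \cite{CFV99,CV01}. For four lines compare \cite{T}.

\begin{lemma}\label{small}
The solutions of \eqref{V} in the following three cases are as stated.

{\rm(a)} Two lines: the normals are orthogonal.

{\rm(b)} Three lines: write the normals as $e_1-e_2$, $e_2-e_3$, $e_3-e_1$ with orthogonal $e_i$, and put $\ep_i=e_i^2$. Up to order and scale, either $\ep=(1,1,1)$ and the multiplicities are equal; or $\ep=(1,1,k)$ with $k\in\Z\setminus\{0,\pm1\}$ and the multiplicities are $\langle k\rangle,1,1$; or $\sum\ep_i=0$ and all multiplicities are $1$. No two of the normals are orthogonal.

{\rm(c)} Four lines, two of them orthogonal: the normals are $e,f,e\pm f$ with $e\perp f$. Either $e^2=f^2$, $m_e=m_f$ and $m_{e+f}=m_{e-f}$, or
\begin{equation}\label{ratio}
m_{e\pm f}=1,\qquad \frac{f^2}{e^2}=\pm\frac{2m_e+1}{2m_f+1}\ne\pm1 .
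\end{equation}
\end{lemma}

In (c) we call $e,f$ the \emph{axes} and $e\pm f$ the \emph{diagonals}. In (b) we call $e_i-e_j$ an axis if $\ep_i=\ep_j$. We use the same words for the corresponding lines. The second case of (b) can be written in the form \eqref{ratio} with $m_f=0$ and $f^2/e^2=2k+1$.

\begin{proof}
Part (a) is immediate. In (b) let $\a_i$ be the normal not involving $e_i$, and put $\sigma=\sum\ep_i$. The equations with $s=1$ say that all $\ep_i\ne0$ and that $M_i(\sigma-\ep_i)/\ep_i$ does not depend on $i$. If $m_i\ge2$, the remaining equations at $\a_i$ say that the other two $\ep_j$ are equal. So if the $\ep_i$ are distinct, then all $M_i=2$ and $\sigma=0$. If $\ep=(1,1,k)$ with $k\ne1$, then $M_1=M_2=2$ and $M_3=k(k+1)$.

In (c) let the normals be $e,f,e+tf,e+t'f$ with $t,t'\in\Q$. Let $g,g'$ be the values of $M_j\a_j^2$ for the last two. The first equations at $e$ and $f$ are $g/t^3+g'/t'^3=0$ and $gt+g't'=0$. Hence $t'=-t$, and the diagonals have a common multiplicity $m$. Normalize $t=1$ and put $a=e^2$, $b=f^2$, $M=m(m+1)$. The remaining equations are
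\[
M_ea^{2s}-M_fb^{2s}+2^{-2s-1}M(a+b)(a-b)^{2s-1}=0,\qquad s=1,\dots,m.
\]
For $a=b$, and for $m=1$, they give the stated answers. Let $a\ne b$ and $m\ge2$. The first two equations give
\[
32M_ea^2=M(3b-a)(a+b),\qquad 32M_fb^2=M(3a-b)(a+b).
\]
Therefore $b/a$ is real and lies between $1/3$ and $3$. By symmetry assume $b/a<1$. Then $4M>32M_e\ge64$, so $m\ge3$. The numbers $a^2$, $b^2$, $(a-b)^2/4$ are distinct and non-zero, so the equations with $s=1,2,3$ contradict the non-vanishing of the Vandermonde determinant.
\end{proof}

Call a vertex \emph{regular} if the reflection in each line through it preserves these lines and their multiplicities. A regular vertex satisfies \eqref{V}. In the examples of section 2 every vertex is regular or occurs in Lemma \ref{small}. For $AG_2$ the non-regular vertices are the points where the three short roots take values $0,\eta,\eta$ modulo $\G$, with $\eta\in\G_1\setminus\G$. They satisfy \eqref{ratio} because $2(3m+1)+1=3(2m+1)$. So Proposition \ref{local} gives the first statement of Theorem \ref{main}.

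For the rest of this section the plane is real Euclidean, and the lines through the vertex have angles $\theta_j\in\R/\pi\Z$. Such configurations were studied in \cite{Mu,FJ}, and their relation to Darboux transformations goes back to \cite{BL}.

\begin{lemma}\label{darboux}
Suppose that \eqref{V} holds. Then
\begin{equation}\label{cot}
\sum_{j\ne i}m_j\cot(\theta_i-\theta_j)=0\quad\text{for all } i,
\end{equation}
and \eqref{V} holds also for the lowered multiplicities $m_j-1$. A line with $m_i\ge2$ which is a line of symmetry for the lowered multiplicities is a line of symmetry for the original ones. Every line of maximal multiplicity is a line of symmetry.
\end{lemma}

\begin{proof}
Put $v(\theta)=\sum M_j\sin^{-2}(\theta-\theta_j)$ and $\mu=\sum m_j$. Equations \eqref{V} say that the Laurent series of $v$ at $\theta_i$ has no terms of orders $1,3,\dots,2m_i-1$. By \cite{DG} this is equivalent to all solutions of
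\begin{equation}\label{ode}
\psi''=(v-\kappa^2)\psi
\end{equation}
being meromorphic for every $\kappa$. We claim that $\phi=\prod\sin^{-m_j}(\theta-\theta_j)$ is a solution for $\kappa=\mu$.

In the variable $z=e^{2i\theta}$ the points $0$ and $\infty$ are regular singular, with exponents $\pm\kappa/2$. For $\kappa>0$ the solution with the larger exponent at $z=0$ is therefore
\[
\psi_\kappa=e^{i\kappa\theta}R_\kappa(z)\prod_j\bigl(1-ze^{-2i\theta_j}\bigr)^{-m_j}
=\mathrm{const}\cdot e^{i(\kappa-\mu)\theta}R_\kappa(z)\,\phi(\theta).
\]
Here $R_\kappa$ is a polynomial of degree at most $\mu$, continuous in $\kappa$, with $R_\kappa(0)=1$. Since $v$ is real, $\psi^*_\kappa(\theta)=\overline{\psi_\kappa(\bar\theta)}$ is also a solution. The behaviour at $z=\infty$ shows that the two solutions are proportional only if $\deg R_\kappa=\mu-\kappa$. If they are independent, their Wronskian is a non-zero constant. Then $R_\kappa$ has no zeros on $|z|=1$, and $\arg(\psi_\kappa/\psi_\kappa^*)$ is strictly monotone on the real line.

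For large $\kappa$ the polynomial $R_\kappa$ has no zeros in $|z|\le1$. Indeed, let $\rho$ be the distance from $\theta$ to the nearest pole. The Volterra equation along vertical rays gives $e^{-i\kappa\theta}\psi_\kappa=1+O(1/\kappa\rho)$ for $\operatorname{Im}\theta\ge0$ and $\kappa\rho\ge1$. So any zeros are within $O(1/\kappa)$ of the poles. Put $\theta=\theta_j+\xi/\kappa$. Then $\xi^{m_j}e^{-i\kappa\theta_j}\psi_\kappa$ converges locally uniformly to a non-zero multiple of the entire function $\xi^{m_j+1/2}K_{m_j+1/2}(-i\xi)$. This function has no zeros with $\operatorname{Im}\xi\ge0$, because the Bessel function $K_\nu$ has no zeros in the closed right half-plane \cite[\S15.7]{W}.

By continuity $R_\kappa$ has no zeros in $|z|\le1$ for all $\kappa>\mu$. If $\psi_\mu$ and $\psi_\mu^*$ were independent, the same would hold for $\kappa=\mu$. Then $\arg(\psi_\mu/\psi^*_\mu)$ would have zero increment over a period, contrary to monotonicity. Hence $\deg R_\mu=0$, which proves the claim.

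Substituting $\phi$ into \eqref{ode} near $\theta_i$ gives \eqref{cot}. The Darboux transformation $\psi\mapsto\phi\,(\psi/\phi)'$ preserves meromorphy and replaces each $m_j$ by $m_j-1$. So the lowered multiplicities satisfy \eqref{V}. The function $1/\phi$ solves the new equation and has the larger exponent at every pole. It therefore inherits any symmetry of the new potential about a pole. If all $m_j=1$, then $1/\phi$ is a sine function and the lines are equally spaced. The last statement follows by induction on the maximal multiplicity.
\end{proof}

\begin{lemma}\label{45}
In a Euclidean plane, a vertex of degree four has two orthogonal lines. If the normals are rational, there are no vertices of degree five.
\end{lemma}

\begin{proof}
Take a line of maximal multiplicity $m$, at the angle $0$. It is a line of symmetry, which proves the first statement. In degree five the other lines have angles $\pm\theta_1,\pm\theta_2$ and multiplicities $a\ge b$. Put $x=\tan^2\theta_1$ and $y=\tan^2\theta_2$. The cross-ratios of the lines are rational, so $x/y$ is the square of a rational number. Equations \eqref{cot} are equivalent to
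\begin{equation}\label{five}
2m+a(1-x)+\frac{4bx(1+y)}{x-y}=0,\qquad a^2x+b^2y=2m(a+b)+a^2+4ab+b^2 .
\end{equation}
If $b\ge2$, subtracting \eqref{cot} for the lowered multiplicities shows that \eqref{five} holds with $m=a=b=1$. Two cases remain.

Let $a=b=1$, and write $x,y=s\pm t$. Then $s=2m+3$, $3t^2=2s(s+1)$ and $3xy=s(s-2)$. Since $t$ and $\sqrt{xy}$ are rational, $6s(s+1)$ and $3s(s-2)$ are perfect squares. If $3\mid s$, then $2(s+1)$ is a square congruent to $2$ modulo $3$. Otherwise $3\mid s-2$, and $s$ is such a square. Both are impossible.

Let $a\ge2$ and $b=1$. Lowering the multiplicities leaves three lines. They are not equally spaced, since then all three would be lines of symmetry for the remaining pair. By Lemma \ref{small}(b) we have $a=2$ and $x=2m-1$. Now \eqref{five} gives $y=17-2m$ and $2m^2-17m+12=0$, which has no integer roots.
\end{proof}

\section{Real planar configurations}

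A \emph{real configuration} is a locally finite set of lines in $\R^2$ with rational normals and positive integer multiplicities, invariant under a lattice of translations and satisfying \eqref{V} at all vertices. The scalar product of the normals is still any complex symmetric form for which they are non-isotropic. We assume that the number $N$ of directions is at least two.

Call a vertex of a planar configuration \emph{complete} if all directions occur at it and it is of one of four kinds: double; triple; quadruple with an orthogonal pair; or formed by six lines at angles of $30^\circ$ for a form proportional to a Euclidean one.

\begin{prop}\label{real}
Every real configuration has a complete vertex.
\end{prop}

This is clear for $N=2$, so we assume $N\ge3$. The lines cut the plane into convex polygons, the \emph{chambers}. We count vertices and chambers modulo a sufficiently sparse lattice of translations. Let $t_j$ be the number of vertices of degree $j$, and $q_j$ the number of chambers with $j$ sides. Euler's formula on the torus gives
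\begin{equation}\label{euler}
t_2=\sum_{j\ge4}(j-3)(t_j+q_j).
\end{equation}
The \emph{type} of a triangular chamber is the triple of the degrees of its vertices. A \emph{right triangle} is a triangular chamber with a double vertex. By Lemma \ref{small}(a) it has only one.

\begin{lemma}\label{flat}
A periodic arrangement of lines, not all parallel, without double vertices has three directions. If all chambers have type $(2,4,4)$, it has four directions.
\end{lemma}

\begin{proof}
In the first case \eqref{euler} shows that all chambers have type $(3,3,3)$. In both cases give each chamber the metric of a fixed Euclidean triangle with angle $\pi/j$ at a vertex of degree $j$. The plane becomes complete and flat, so the chambers form the standard tiling by reflections, and our lines become its lines. These fall into three, respectively four, families of pairwise disjoint lines. Disjoint lines are parallel.
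\end{proof}

We may therefore assume that there is a double vertex. The form is then non-degenerate. Up to a factor it is non-real, Euclidean or Lorentzian.

\subsection{Non-real forms}

Suppose that the form is not proportional to a real one. Then there is only one orthogonal pair of real directions. Call the corresponding lines horizontal and vertical. By Lemma \ref{small}(c), no quadruple vertex lies on both a horizontal and a vertical line. No triple vertex lies on either. Indeed, orthogonality of one of its normals to a real direction makes some ratio $\ep_i/\ep_j$ real, and $\sum\ep_i=0$ then makes the form proportional to a real one.

A chamber has at most four double vertices. A non-double vertex belongs to at most four right triangles for each horizontal or vertical line through it, and each right triangle has two non-double vertices. Counting the corners at double vertices, we get
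\[
4t_2\le4\sum_{j\ge4}q_j+2t_4+4\sum_{j\ge5}t_j .
\]
By \eqref{euler}, $t_j=0$ for $j\ge4$. So all vertices on a horizontal line are double, contrary to $N\ge3$.

\subsection{Euclidean forms}

The equations \eqref{V} with $s=1$ read $\sum_{j\ne i} M_j\cos(\theta_j-\theta_i)/\sin^3(\theta_j-\theta_i)=0$. They show that the angle between consecutive lines at a non-double vertex is acute. So every chamber is a triangle or a rectangle. A chamber adjacent to a rectangle is a rectangle, so for $N\ge3$ all chambers are triangles.

At a triple vertex three consecutive angles consist of two equal \emph{base} angles $\ge60^\circ$, adjacent to an axis, and an \emph{apex} angle $\le60^\circ$. Their squared tangents are $2m+1$ and $(2m+1)/m^2$ for some integer $m\ge1$. The values $\ge1$ among these numbers are integers or $5/4$, and none of them has the form $m^2/(2m+1)$. Hence:
\begin{equation}\label{star}
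\text{two angles at triple vertices never add up to } 90^\circ .
\end{equation}
At a quadruple vertex the consecutive angles, starting from an axis, are $\vf$, $90^\circ-\vf$, $90^\circ-\vf$, $\vf$. If $\vf<45^\circ$, the diagonals have multiplicity $1$, and the other axis has larger multiplicity than the starting one.

Give a triangle of type $(a,b,c)$ the charge $\frac1a+\frac1b+\frac1c-1$. The total charge is zero by Euler's formula. By \eqref{star} and Lemma \ref{45}, only the type $(2,3,4)$ has positive charge, namely $1/12$.

Let $dpw$ be such a triangle, with $d,p,w$ of degrees $2,3,4$ and with angle $\vf$ at $w$. By \eqref{star}, $\vf\ne45^\circ$. Denote the three adjacent triangles by $pwv$, $dwo$ and $dpw'$. We pass the charge of $dpw$ to $pwv$ if $v$ is not double, and to $dwo$ if $v$ is double.

Suppose that $v$ is double. We claim that $pw$ is an axis at $p$ and that $o$ has degree at least six. The angles of $dpw$ and $pwv$ at $w$ are not complementary, by \eqref{star}, so they are equal. Thus $pw$ is an axis at both ends, $\vf\le30^\circ$, and $wo$ is the other axis at $w$, of multiplicity at least $2$. The angle of $dwo$ at $o$ is $\vf$, so $o$ is not triple, by \eqref{star}. If $o$ were quadruple, $ow$ would be an axis at $o$. The angle $dow'$ would then be $90^\circ-\vf$, giving $|dw'|>|dw|$. But the angle $dpw'$ is the apex angle at $p$, so $|dw'|\le|dw|$. This proves the claim.

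A triangle of type $(3,3,4)$ receives at most once. Otherwise the two donors would have complementary angles at the quadruple vertex, hence also at their triple vertices. So the possible recipients are as follows.
\[
\begin{array}{c|cccc}
\text{type}&(3,3,4)&(3,4,4)&(3,4,j),\ j\ge6&(2,4,j),\ j\ge6\\ \hline
\text{initial charge}&-1/12&-1/6&\le-1/4&1/j-1/4\\
\text{receives at most}&1/12&1/6&1/12&1/12
\end{array}
\]
All final charges are non-positive, so all of them are zero. Thus the only types are $(3,3,3)$, $(2,4,4)$, $(2,3,6)$, $(2,3,4)$, $(3,3,4)$, $(3,4,4)$, $(2,4,6)$. Moreover, every triangle of the last three types receives the maximal amount.

\medskip\noindent\emph{Case 1: there is a vertex $o$ of degree six.} The twelve triangles at $o$ are right. They form a hexagon whose sides contain the six double neighbours of $o$ and whose corners are triple or quadruple. We show that all angles at $o$ equal $30^\circ$.

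Let $w$ be a quadruple corner, and let $ww'$ be a side with double vertex $d$. The triangle $dwo$ receives from a triangle $dpw$, so $pw$ is an axis at $p$. By \eqref{star} the corner $w'$ is quadruple too, so $pw'$ is also an axis at $p$. Hence the angles at $p$ are $60^\circ$, and the angles $dow$ and $dow'$ are $30^\circ$. This continues around the hexagon.

Now let all corners be triple. The three angles at a corner are two angles inside the hexagon and its exterior angle. Consider a side with double vertex $d$, and let $x$ be the neighbour of $d$ opposite to $o$. At both ends of the side, the tangent of the exterior angle is $|dx|/|do|$ times the tangent of the adjacent inner angle. So if one exterior angle is an apex angle smaller than $60^\circ$, then so are its neighbours, and hence all six. This is impossible, since their sum is $360^\circ$. Therefore all exterior angles equal $60^\circ$, and again the angles at $o$ are $30^\circ$.

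Let $D$ be the set of the six directions at $o$. Suppose two consecutive lines at some vertex have directions in $D$. By the description of the vertices of degrees $2,3,4,6$, all directions at that vertex lie in $D$. Passing from triangle to adjacent triangle, we see that $o$ is complete.

\medskip\noindent\emph{Case 2: all degrees are at most four.} If there is no triangle of type $(2,3,4)$, only the types $(3,3,3)$ and $(2,4,4)$ occur. They cannot be adjacent, so Lemma \ref{flat} applies.

Otherwise take $dpw$ as above, and let $d,p,v,p^*,d^*$ be consecutive neighbours of $w$. The vertex $v$ is not double. We claim that $p^*$ is triple and $d^*$ is double.

If $v$ is triple, then $p^*$ is not double, since $pwv$ receives only once. The triangle $wvp^*$ receives nothing across $wv$. So it has type $(3,3,4)$ and receives across $wp^*$, as claimed.

If $v$ is quadruple, then $pwv$ also receives across $pv$, from a triangle with some angle $\vf'\ne45^\circ$ at $v$. The angle of $pwv$ at $p$ is $\vf+\vf'<90^\circ$. Its angle at $w$ is $\vf$ or $90^\circ-\vf$, and its angle at $v$ is $\vf'$ or $90^\circ-\vf'$. Only the second choices give the sum $180^\circ$. So $wv$ is an axis at both ends, and $wvp^*$ is the mirror image of $wvp$. It is acute, so it has type $(3,4,4)$ and receives across $wp^*$, as claimed.

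By \eqref{star} the angles of $dpw$ and $d^*p^*w$ at $w$ are not complementary. So they are equal, $dd^*$ is an axis at $w$, and $pw$ has multiplicity $1$. The triangle $dpw'$ also has type $(2,3,4)$, so $pw'$ has multiplicity $1$ as well. By Lemma \ref{small}(b), $pd$ is an axis at $p$, and $dpw'$ is the mirror image of $dpw$. Thus the vertices on the line $dw$ are alternately double and quadruple, and all the quadruple ones have the same four directions. Every direction occurs at some vertex of this line, so $w$ is complete.

\subsection{Lorentzian forms}

Choose coordinates in which the light lines have slopes $\pm1$. A line is \emph{flat}, with direction vector $(\cosh\theta,\sinh\theta)$, or \emph{steep}, with direction vector $(\sinh\theta,\cosh\theta)$. We call $\theta$ its \emph{parameter}. Orthogonal lines have opposite kinds and equal parameters. Changing coordinates, we may add a constant to all parameters, change all their signs, exchange the two kinds, or apply a central symmetry.

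With $\theta_{ji}=\theta_j-\theta_i$, the equation \eqref{V} for $s=1$ is
\[
\sum_{j\text{ of the same kind as }i}M_j\frac{\cosh\theta_{ji}}{\sinh^3\theta_{ji}}
=\sum_{j\text{ of the other kind}}M_j\frac{\sinh\theta_{ji}}{\cosh^3\theta_{ji}} .
\]
Applying it to the line of largest parameter of either kind, we get the following property.

\medskip
(E) \emph{Both kinds occur at every vertex. At a non-double vertex the largest parameter of each kind exceeds the smallest parameter of the other kind.}
\medskip

In particular, at a triple vertex the parameter of the minority line lies strictly between the other two. A corner of a chamber contains at most one light ray, and we call it \emph{sharp} if it contains none. Corners containing $\pm(1,1)$ are bounded by the lines of largest parameter of each kind. Corners containing $\pm(1,-1)$ are bounded by those of smallest parameter. Along the boundary of a chamber the direction crosses four light rays in total: two at a sharp corner and one at any other. So a chamber is a triangle with one sharp corner or a quadrilateral with none.

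A vertex $p$ has at most one double neighbour in each of the four sectors between the light rays. Indeed, let $d,d'$ be two, put $p=0$, and choose the sign of the form so that $d^2>0$. The perpendicular line at $d$ does not cross the edge $pd'$, and vice versa. So $0<(d,d')\le\min(d^2,d'^2)$, contrary to the reverse Cauchy--Schwarz inequality.

It follows that a vertex with $a$ flat and $b$ steep lines is the sharp corner of at most
\begin{equation}\label{sharp}
2\min(2,a-1)+2\min(2,b-1)
\end{equation}
right triangles. This number equals $4(a+b-3)$ if $a+b=4$, and it is smaller if $a+b\ge5$.

Suppose a triple vertex $p$ is the sharp corner of a right triangle $pdz$, with $d$ double. Normalize so that $p=(0,0)$, $d=(1,0)$ and $z$ lies below $d$. The steep line at $p$ has negative parameter, so it diverges upwards from the vertical line at $d$. Hence the chamber above $pd$ is a quadrilateral. We say that its corner $p$ is \emph{marked along} $pd$. The side $pd$ is of the majority kind at $p$, so different triangles mark different corners.

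Now count the $4t_2$ corners at double vertices. Those in quadrilaterals, together with those in triangles whose sharp corner is triple, number at most $4q_4$. The others are bounded by \eqref{sharp}. Comparison with \eqref{euler} forces equality everywhere. Thus:
\begin{itemize}
\item[(i)] all degrees are at most four, and every quadruple vertex attains the bound \eqref{sharp};
\item[(ii)] every corner of a quadrilateral is double or marked.
\end{itemize}

\noindent\emph{Step 1: no vertex has two lines of each kind.} At such a vertex all eight chambers are triangles and four neighbours are double. So the double neighbours alternate with the others. They lie on the line of larger parameter of one kind and on the line of smaller parameter of the other kind. Call the first of these parameters the height, and choose such a vertex $w$ of maximal height. Normalize so that $w=(0,0)$, the flat parameters are $a<0$ and $0$, the height is $0$, and $d=(1,0)$ is a double neighbour. By (E), the smaller steep parameter $b$ is negative. Let $x$, $z$, $y$ be the neighbours of $d$ above, below and to the right.

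The other triangles on the edges $wx$ and $wz$ have double vertices on the steep line of parameter $b$. So flat lines of parameter $b$ pass through $x$ and $z$.

At $x$ the largest flat parameter is $b$, and the lines $xw$, $xd$ are steep with non-negative parameters. By (E) there is a third steep line, of negative parameter. It forms a sharp corner with $xd$, so it passes through $y$.

At $z$ the smallest steep parameter is $0$, and there are flat lines of parameters $a$ and $b$. By (E) there is a third flat line, of positive parameter. By (ii) the chamber to the right of $dz$ is a triangle, so this line also passes through $y$.

Thus $y$ has two flat lines, the smaller parameter being $0$, and a steep line of negative parameter. By (E) it has a steep line of positive parameter. So $y$ has two lines of each kind. Its double neighbour $d$ lies on the flat line of smaller parameter, so its height is positive. This contradicts the choice of $w$.

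\medskip\noindent\emph{Step 2: there are no marked corners.} Suppose there are. Changing signs if necessary, we may assume that some corner is marked along the majority line of larger parameter. Choose one for which this parameter is maximal, and normalize $p,d,z$ as above. Let $pdxp'$ be the quadrilateral, and let $y$ be the neighbour of $d$ to the right.

The steep sides of the quadrilateral diverge upwards, so no corner of it is marked along $xp'$. If $x$ were double, $p'$ would be neither double nor marked. So $x$ is marked along $xd$, and $xdy$ is a triangle with sharp corner $x$. At $y$ the smallest flat parameter is $0$ and the smallest steep parameter is negative. By (E) there is a second steep line at $y$, so by Step 1 there is only one flat line. In the same way $z$ has only one steep line.

The chamber with corners $z,d,y$ is not sharp at any of them, so it is a quadrilateral. Its corner $z$ is marked along the flat line of largest parameter at $z$. This parameter is positive by (E), contrary to the choice of $p$.

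\medskip\noindent\emph{Step 3.} All corners of quadrilaterals are now double. A chamber adjacent to a quadrilateral would again be one, and $N\ge3$, so all chambers are triangles. The sharp corner of any right triangle is a quadruple vertex with three lines of one kind. Call the middle one of these three a \emph{middle line}. By (i), both neighbours of a quadruple vertex on its middle line are double.

Let $d$ be a double vertex. If one triangle at $d$ is sharp at $w$, then $dw$ is the middle line at $w$, and both triangles on $dw$ are sharp at $w$. The other two triangles at $d$ must then be sharp at the opposite neighbour. So the vertices on a middle line are alternately double and quadruple, and it is the middle line at each quadruple one. Every double or quadruple vertex lies on exactly one middle line. In particular the middle lines are pairwise disjoint, hence parallel. Deleting them leaves only triple vertices, and so three directions by Lemma \ref{flat}. Thus $N=4$. Two directions are orthogonal, so any quadruple vertex is complete. This finishes the proof of Proposition \ref{real}.

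\section{Configurations of rank two}

We return to complex lines. In this section we use only the vertex equations and the periodicity, so the next lemma applies to real configurations too.

\begin{lemma}\label{rec}
A planar configuration with a complete vertex and $N\ge3$ directions is a translate of one listed in section 2. It has a complete vertex at which every direction occurs with its maximal multiplicity.
\end{lemma}

\begin{proof}
Put the origin at the complete vertex. We make two preliminary observations.

Suppose three normals add up to zero, and at every vertex where two of them occur, so does the third. Then the three sets of polar values $(\a,x)$ coincide and form a group. Indeed, they contain $0$, and if two of three numbers with zero sum lie in their sets, so does the third.

Next, if all vertices are regular, we have a reflection configuration. The reflection $s_H$ certainly preserves the lines crossing $H$. A line parallel to $H$ passes through a regular vertex of degree at least three, where it is the mirror image of one crossing line in another. So its image also belongs to the configuration, with the same multiplicity.

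If $N=3$, all vertices are triple. The first observation and Lemma \ref{small}(b) give a reflection configuration, $A_{2,1}(k)$ or $A_{2,2}(k)$.

Let $N=4$, with normals $e,f,e\pm f$. If $e^2=f^2$, there are no triple vertices, and all vertices are regular. Otherwise we may assume that $k=f^2/e^2$ satisfies $|k|>1$. By Lemma \ref{small}, every non-double vertex has the normals $e,e\pm f$ and possibly $f$. So the polar values of $2e$ and $e\pm f$ form one group $\G$. Intersecting with the diagonal $(e-f,x)=0$ shows that the polar values of $f$ lie in $\frac12\G$. Every diagonal meets $(f,x)=0$ in a quadruple vertex, so it has multiplicity $1$. Relation \eqref{ratio} at all points with $(e,x)\equiv(f,x)\equiv\eta \pmod\G$ now gives $BC(1,1)$.

Let $N=6$. At a vertex of degree six, number the lines cyclically and put $D_i=M_{i+1}-M_{i-1}$. Then \eqref{V} gives $9D_i+D_{i-1}+D_{i+1}=0$, so $D_i=0$ and the vertex is regular. Triple vertices are equilateral, hence regular. The directions form two equilateral classes. A quadruple vertex has three lines of one class, with multiplicities $3m+1,1,1$, and one line of the other class, of multiplicity $m$ and orthogonal to the first.

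We may assume that a quadruple vertex exists. Let $\b_1,\b_2,\b_3$, with zero sum, be the class occurring three times at it. By the first observation, the polar values of the $\b_i$ form a group $\G_1$, and those of the $\b_i-\b_j$ form a group $\G$. We use the coordinates $b_i=(\b_i,x)$. At our quadruple vertex we may assume $b_1-b_2\in\G$, and then $3b_1\notin\G$. Keep this $b_1$, and let $b_1-b_2$ be any element $a\in\G$. At the resulting vertex $b_3-b_1=a-3b_1\notin\G$. The vertex is not double, so all $b_i\in\G_1$. Thus $\G\subset\G_1$.

If $b\in\G_1$ and $3b\notin\G$, the vertex $(b,b,-2b)$ and its permutations are quadruple. So the lines $b_i=b$ have multiplicity $1$ and the lines $b_i=-2b$ do not. Applying the same statement to $-2b$ shows that $6b\in\G$. Hence $\G_1/\G$ is annihilated by $6$ and has an element $\eta$ of order two. The vertex $(\eta,-\eta,0)$ shows that $b_3=0$ has multiplicity greater than $1$. If there were an element $t$ of order three, the regular triple vertex $(t+\eta,-t-\eta,0)$ would show that this multiplicity is $1$. So $\G_1\subset\frac12\G$.

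The regular vertices show that the lines $b_i\in\G$ have a common multiplicity, and so do the lines $b_i-b_j\in\G$. The quadruple vertices then give the multiplicities of $AG_2$.

The last statement is clear from the list. For a reflection configuration, intersect lines of maximal multiplicity in two adjacent directions.
\end{proof}

\begin{theorem}\label{rank2}
Every irreducible locus configuration of rank two is a translate of one listed in section 2. The same holds for the configuration of lines of any plane containing at least three directions.
\end{theorem}

\begin{proof}
It suffices to find a complete vertex. Take coordinates in which the normals have integer components. The polar values span a finite-dimensional $\Q$-subspace $U\subset\C$, and all vertices lie in $U^2$. For a $\Q$-linear map $\lambda:U\to\R$, replace each line $(\a,x)=c$ by the real line $(\a,x)=\lambda(c)$. We keep the scalar products of the normals.

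In the trigonometric case take $\lambda$ injective. It preserves all incidences, so we get a real configuration with the same vertices. Proposition \ref{real} applies.

In the elliptic case take $\lambda$ with kernel $\Q\omega$, where $0\ne\omega\in\G$. Then $\lambda(\G)$ is infinite cyclic, so the image is a locally finite periodic arrangement. Give each of its lines the maximal multiplicity of its preimages. Every vertex of the image is $\lambda(x_0)$ for some vertex $x_0$. The preimages of the lines through it are the lines with $c-(\a,x_0)\in\Q\omega$. They cut out a real configuration on the slice $x_0+\omega\R^2$. Its vertices lie in $x_0+\omega\Q^2$ and are vertices of the original configuration, with all their lines present.

By Proposition \ref{real} and Lemma \ref{rec}, the slice has a vertex at which all its directions occur with maximal multiplicities. (This is obvious if it has two directions.) So \eqref{V} holds at $\lambda(x_0)$, and the image is itself a real configuration. By Proposition \ref{real} it has a complete vertex. The slice over this vertex contains a complete vertex of the original configuration.
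\end{proof}

\section{Configurations of higher rank}

Let the configuration be irreducible of rank $n\ge3$. Fix $0\ne\omega\in\G$. For a rational normal $\a$, let $P_\a$ be the group of periods of the multiplicity of $\{(\a,x)=c\}$ as a function of $c$. Scale $\a$ so that $P_\a\cap\Q\omega=\Z\omega$. We call the resulting vectors $\pm\a$ \emph{roots} and denote their set by $\Sigma$. From now on $m_\a$ is the maximal multiplicity in the direction $\a$. A root is \emph{split} if it has two polar values differing by $\omega/2$.

In a reflection configuration, two parallel hyperplanes with values differing by $t$ produce the translation by $t\a^\vee$. Hence the numbers $(\b,\a^\vee)$ are integers, and they are even if $\a$ is split. By Theorem \ref{rank2}, the roots in any plane therefore form one of the following systems, up to signs and scale.
\begin{itemize}
\item An orthogonal pair, or a root system $A_2$, $B_2$ or $G_2$ with $m_\a$ depending only on $\a^2$. The configurations $AG_2$ give $G_2$.
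\item Type $\mathsf A$: three roots with zero sum, squares $2,k+1,k+1$ and multiplicities $\langle k\rangle,1,1$, where $k\in\Z$ and $\langle k\rangle\ge2$.
\item Type $\mathsf H$: three roots of multiplicity $1$ with zero sum, whose squares also have zero sum.
\item Type $\mathsf B$: the roots $e,f,e\pm f$, with $e\perp f$ and \eqref{ratio}.
\item Type $\mathsf C$: the roots $2e,2f,e\pm f$, with $e\perp f$ and \eqref{ratio}.
\end{itemize}
We call the last four types \emph{deformed}. A root $\rho$ is \emph{reflective} if the linear reflection $s_\rho$ preserves $\Sigma$. This can be checked plane by plane, and every deformed plane contains a non-reflective root. The following properties are read off from the list.
\begin{itemize}
\item[(P1)] If $m_\rho\ge2$, then $\rho$ is reflective. If $\rho$ is reflective and $\delta\ne\pm\rho$ is a root, then $h=(\delta,\rho^\vee)$ is an integer with $|h|\le3$, and $\delta-j\rho\in\Sigma$ for $j$ between $0$ and $h$. Outside type $\mathsf B$, the values $|h|=2,3$ occur only for $\rho$ short and $\delta$ long in $B_2$, $G_2$ respectively, and then $\delta^2=|h|\rho^2$.
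\item[(P2)] If two roots are neither proportional nor orthogonal, their sum or difference is a root. The only exception is the pair of diagonals in type $\mathsf B$, whose half-sum and half-difference are roots.
\item[(P3)] If $\a,\b,\a-\b$ are roots, no two of them orthogonal, then two of their squares are equal or the three squares have zero sum.
\item[(P4)] If $\a,\b,\a-\b$ are roots, $\a^2=\b^2$ and $\a+\b\notin\Sigma$, then $2\a^2/(\a-\b)^2\in\Z$.
\end{itemize}

Suppose no plane is deformed. Then $\Sigma$ is an irreducible root system of rank at least three, so it contains no $G_2$. By Theorem \ref{rank2}, every plane with at least three directions carries a reflection configuration. Every direction lies in such a plane, so the whole configuration is a reflection configuration. \emph{From now on we assume that some plane is deformed.}

\subsection{Configurations $A_{n,1}(k)$ and $A_{n,2}(k)$}

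Assume that every plane has at most three directions.

\begin{lemma}\label{triangle}
Let a plane $\pi$ have the roots $p_i-p_j$, where $i\ne j$ and $i,j\in\{1,2,3\}$. Let $\delta\notin\pi$ be a root not orthogonal to $\pi$. Then $\pm\delta=p_i-q$ for some $i$ and some point $q$ such that each $p_j-q$ is a root orthogonal to the opposite side of the triangle $p_1p_2p_3$.
\end{lemma}

\begin{proof}
Consider the roots in the triangular lattice $\delta+\sum\Z(p_i-p_j)$, and join those which are neighbours in the lattice. A lattice line contains at most two roots. If it contains two, they are neighbours. If it contains one, that root is orthogonal to the line. A root with a neighbour is not orthogonal to $\pi$, so it has at least two neighbours. Hence the component of $\delta$ contains a cycle.

A shortest cycle is a triangle. Indeed, a cycle meeting three consecutive parallel lines meets the middle one in two non-consecutive vertices, and these are joined by a chord. Any other cycle is a triangle or a rhombus, and a rhombus has a chord. If the triangle is the whole component, the lemma follows.

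Otherwise a vertex of the triangle has a neighbour along the line parallel to the opposite side. We get a rhombus $g\pm e_1$, $g\pm f$, where $2e_1$ and $f\pm e_1$ are roots of $\pi$. The roots $g\pm f$ have no neighbours in the direction $e_1$, since that would give three collinear roots. So $g,f\perp e_1$. Neither $2f$ nor $2g$ is a root, so the roots $2e_2=g+f$ and $2e_3=g-f$ are orthogonal. Now all $2e_i$ and $e_1\pm e_2\pm e_3$ are roots. By (P4) the numbers $j_i=(e_1^2+e_2^2+e_3^2)/(2e_i^2)$ are non-zero integers. They differ from $1$, since a plane with three directions has no orthogonal pair. So $1/j_i\le1/2$, whereas $\sum1/j_i=2$.
\end{proof}

\begin{prop}\label{typeA}
The configuration is a translate of $A_{n,1}(k)$ or $A_{n,2}(k)$.
\end{prop}

\begin{proof}
Take a maximal set of points $p_i$ whose differences are roots and which contains a triangle spanning a deformed plane. By Lemma \ref{triangle}, opposite edges of each tetrahedron in this set are orthogonal. So $\ep_i=(p_i-p_j,p_i-p_l)$ depends only on $i$, for distinct $i,j,l$. The differences thus have the scalar products of $e_i-e_j$, where the $e_i$ are orthogonal and $e_i^2=\ep_i$. The $\ep_i$ are not all equal.

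Suppose a root $\delta$ is not one of the differences and is not orthogonal to all of them. By Lemma \ref{triangle}, the function $i\mapsto(\delta,p_i)$ takes exactly two values, on sets $J$ and $J'$. The lemma also shows that, after a change of the sign of $\delta$, we have $\delta-(p_i-p_j)\in\Sigma$ for all $i\in J$, $j\in J'$. The number $(\delta,p_i-p_j)$ equals $\ep_i$ if $|J'|\ge2$, and it equals $\ep_j$ if $|J|\ge2$. So one of the two sets has a single element. If $J=\{i\}$ we can add the point $p_i-\delta$, and if $J'=\{j\}$ we can add $p_j+\delta$. This contradicts maximality. By irreducibility, $\Sigma$ consists of the differences.

We now argue as in \cite{CV01}. By Lemma \ref{small}(b), four of the $\ep_i$ cannot be distinct. So some value is repeated, and we normalize it to $1$. Any other value is an integer $k$ with $|k|\ge2$, and it is not repeated. Two such values satisfy $1+k+k'=0$. This gives the squares in section 2. In both cases $\sum1/\ep_i\ne0$, so the vectors $p_i-p_1$ are linearly independent. Choose the origin on one polar hyperplane for each of them, and apply Theorem \ref{rank2} to all triangles.
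\end{proof}

\subsection{Configurations $BC(n-1,1)$}

Assume now that some plane has at least four directions.

\begin{lemma}\label{short}
Suppose there are no planes of type $\mathsf B$.

{\rm(a)} The short roots of a plane $G_2$ are not all reflective.

{\rm(b)} Let the short roots $\rho,\rho'$ of a plane $B_2$ be reflective and not short in any $G_2$. For a root $\delta$ outside this plane, the pair $\bigl((\delta,\rho^\vee),(\delta,\rho'^\vee)\bigr)$ is $(0,0)$, $(\pm1,\pm1)$, $(\pm2,0)$ or $(0,\pm2)$. Each long root $\ell$ of the plane is reflective, and $|(\delta,\ell^\vee)|\le1$ for all roots $\delta\ne\pm\ell$.
\end{lemma}

\begin{proof}
Let the short roots have square $1$.

(a) Let $\b_1,\b_2,\b_3$ be reflective short roots with zero sum. Some root $\delta$ outside the plane is not orthogonal to it. By (P1), up to order and sign the numbers $(\delta,\b_i^\vee)$ are $(j,-j,0)$ with $j\in\{1,2,3\}$, or $(2,-1,-1)$. If $j=3$, the root $\delta-\b_1$ has square $1$ and values $(1,-2,1)$, contrary to (P1). So the values $\pm3$ never occur outside the plane. If $j=1,2$, one of $\delta\pm(\b_1-\b_3)$ is a root by (P2), and it has a value $\pm3$. In the last case $\delta$ and $\delta'=\delta-\b_1+\b_2$ are roots of square $2$, and their difference has square $3$. By (P4), $\delta+\delta'$ is a root. It has square $5$ and values $(1,1,-2)$, contrary to (P1).

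(b) Both values are at most $2$ in absolute value. For the pair $(2,2)$, the root $\delta-\rho$ would have square $1$ and pair $(0,2)$, contrary to (P1). For $(2,1)$, property (P2) with $\rho-\rho'$ would give the pair $(4,-1)$ or $(0,3)$. For $(1,0)$, property (P2) with $\rho+\rho'$ would give $(3,2)$ or $(-1,-2)$. So only the stated pairs remain, and $(\delta,\ell^\vee)\in\{0,\pm1\}$. If this value is $1$, then $\delta+\ell\notin\Sigma$, so $s_\ell\delta=\delta-\ell\in\Sigma$.
\end{proof}

Call a rational number \emph{odd} if its numerator and denominator are odd.

\begin{lemma}\label{grading}
After rescaling, there are a vector $e$ with $e^2=1$ and a set $F=-F$ of vectors orthogonal to $e$ with the following properties.

{\rm(a)} The roots not orthogonal to $e$ are $\pm e+f'$ for $f'\in F$, together with either $\pm e$ or $\pm2e$. All squares $f'^2$ are odd.

{\rm(b)} Some $f\in F$ has square $k$ with $|k|>1$ and is orthogonal to $F\setminus\{\pm f\}$.
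\end{lemma}

We call $(\delta,e)$ the \emph{level} of a root $\delta$. Property (a) has the following consequence. By (P2), a root of level $0$ which is not orthogonal to all roots of level $1$ is a difference of two of them. By irreducibility, every root of level $0$ is such a difference.

\begin{proof}
\emph{Case 1: there is a plane of type $\mathsf B$.} Write it as $e,f,e\pm f$ with $e^2=1$, $f^2=k$ and $|k|>1$. Then $e$ is split. By Theorem \ref{rank2}, in a plane with at least three directions a split root is short in $B_2$, or an axis in type $\mathsf B$, or short in $AG_2$. In the last case all short roots of the plane are split and have $m_\a\ge4$.

Suppose $e,\b,\b'$ are short roots of $AG_2$ with zero sum. Since $m_{e+f}=1$, the numbers $(e+f,\b^\vee)$ and $(e+f,\b'^\vee)$ lie in $\{0,\pm2,\pm3\}$. Their sum is $-2$, so one of them vanishes, say the first. Then $(f,\b^\vee)=1$, so $f$ and $\b$ are short roots of an $AG_2$. This gives $k=1$, a contradiction. Hence (a) holds, with the roots $\pm e$ and with $F\subset\Sigma$.

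Let $f'\in F\setminus\{\pm f\}$ be non-orthogonal to $f$. Property (P2) for $e+f$ and $f'$ gives $f\pm f'\in F$ for one of the signs. So $F$ contains $f_1=f,f_2,f_3$ with zero sum. The numbers $2(f_i,f_j)$, $i\ne j$, are odd, so $e+f_i$ and $e+f_j$ are not orthogonal. By (P2), each $f_i-f_j$ is a root or twice a root. Hence the $f_i$ are short roots of a $G_2$. Now (P4) for $e+f_1$ and $e+f_2$ gives $2(1+k)/(3k)\in\Z$. For $|k|>1$ this forces $k=2$, which is not odd. So (b) holds.

\medskip\noindent\emph{Case 2: there is no plane of type $\mathsf B$, but there is one of type $\mathsf C$.} Write it as $2e,2f,e\pm f$ with $e^2=1$, $f^2=k$ and $|k|>1$. Then $m_{2e}\ge2$. By Lemma \ref{short}(a), no root with $m_\a\ge2$ is short in a $G_2$. Suppose $2e$ and $\nu$ are the short roots of a $B_2$. Lemma \ref{short}(b) gives $(e+f,\nu^\vee)=\pm1$. So $(2f,\nu^\vee)=\pm2$, and $k=2$ by (P1), which is false. Hence (a) holds, with the roots $\pm2e$. The squares in $F$ are odd by the list of planes.

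Let $f'\in F\setminus\{\pm f\}$ be non-orthogonal to $f$. By (P2) we may assume that $f''=f'-2f\in F$. The numbers $(e+f',e+f)$ and $(e+f'',e-f)$ have sum $2+2k\ne0$, so $f'-f=f''+f$ is a root. Thus $-e+f''$, $f'-f$, $e+f'$ are three collinear roots. Their plane has only the levels $0,\pm1$, so it is not $G_2$. It is $B_2$ or of type $\mathsf C$, so the two outer roots are orthogonal. That is, $(f',f'')=1$.

Apply (P3) to $\delta=e+f'$, $\delta'=e+f''$ and their difference $2f$. We have $(\delta,\delta')=2$ and $\delta^2+\delta'^2=4+4k$. The sum of the three squares is $4+8k\ne0$. If $\delta^2=\delta'^2$, then (P4) gives $1/k\in\Z$, which is false. So, up to exchanging $\delta$ and $\delta'$, we have $\delta'^2=4k$ and $\delta^2=4$. Their plane then has type $\mathsf A$ or $\mathsf C$, with axis $\delta$. Hence $m_{2f}=1$, and by \eqref{ratio}
\[
2m_\delta+1\ge|4k-1|>3|k|=2m_{2e}+1 .
\]
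On the other hand, $\delta$ and $2e$ are not orthogonal, have equal squares, and both have multiplicity at least $2$. By the list of planes $m_\delta=m_{2e}$. This contradiction proves (b).

\medskip\noindent\emph{Case 3: there are no planes of types $\mathsf B$ and $\mathsf C$.} We first show that every short root $\rho$ of a plane $\pi$ of type $B_2$ or $G_2$ is reflective. Otherwise $\rho$ lies in a plane of type $\mathsf H$, or in a plane of type $\mathsf A$ where it is not the axis.

In type $\mathsf A$, let $\nu$ be the axis, with $\nu^2=2$ and $\rho^2=k+1$. A root not orthogonal to $\nu$ has square $k+1$, $-k$, $2/3$, $1$, $2$, $4$ or $6$. The long roots of $\pi$ have square $2(k+1)$ or $3(k+1)$. The only possibility is that $\pi$ is $B_2$ and $k=2$. Then $(\ell,\nu^\vee)\in\{0,\pm3\}$ for the long roots $\ell$. This contradicts $(\rho,\nu^\vee)=\pm1$, since $\rho$ is a half-sum of long roots.

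In type $\mathsf H$, replace the form by the real part of a generic multiple of it. The types of planes are defined by real linear relations, so they are preserved. Normalize $\rho^2=1$. There is a root $\delta$ with $m_\delta=1$ and $\delta^2=-A<0$ which is not orthogonal to $\pi$. For any such $\delta$ and any root $\gamma\in\pi$ not orthogonal to it, the list of planes gives
\[
|(\delta,\gamma)|=|A-\gamma^2|\ \text{ if } m_\gamma=1;\qquad
|(\delta,\gamma)|=\tfrac12\gamma^2,\quad A=\tfrac12m_\gamma\gamma^2\ \text{ if } m_\gamma\ge2 .
\]
The short roots have multiplicity $1$. If $\pi$ is $G_2$, it follows that $\delta$ is orthogonal to one short and one long root, hence to $\pi$, which is false. So $\pi$ is $B_2$, and a non-zero $|(\delta,\ell)|$ for a long root $\ell$ equals $|A-1|$ or $2|A-1|$.

If $m_\ell=1$, this gives $A\in\{3/2,4/3\}$. The third root in the plane of $\delta$ and $\ell$ then has square $-1/2$ or $-2/3$, and the same argument applied to it gives a contradiction. If $m_\ell\ge2$, we get $A=2$, and the projection of $\delta$ to $\pi$ is a short root $\rho'$. The reflections in the two long roots give $\delta-2\rho'\in\Sigma$. This is impossible, because the plane of $\delta$ and $\rho'$ has type $\mathsf H$.

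So all short roots are reflective. By Lemma \ref{short} there is no $G_2$, and all roots in planes $B_2$ are reflective. Take such a plane $2e,2f_1,e\pm f_1$ with $e^2=f_1^2=1$. Then (a) holds with the roots $\pm2e$. For $f'\in F$, either $f'^2=1$ and the plane of $e,f'$ is $B_2$, or $f'^2$ is an odd integer of absolute value at least $3$.

If all roots of level $1$ were reflective, so would be those of their differences which are roots, and hence all roots. So some root $\a=e+f$ is not reflective. It lies in no $B_2$, so $k=f^2$ is an odd integer with $|k|\ge3$. By Lemma \ref{short}(b) and (P1), $f$ is orthogonal to every element of $F$ of square $1$. It remains to show that all $f'\in F\setminus\{\pm f\}$ have square $1$.

Suppose $f'^2=k'\ne1$ and $f'\perp f_1$. The roots $e+f_1$, $e+f'$, $f'-f_1$ have squares $2,1+k',1+k'$, so $m_{e+f_1}=\langle k'\rangle$. In the same way $m_{e+f_1}=\langle k\rangle$. Both $k$ and $k'$ are odd, so $k'=k$. Let $\b\ne\pm\a$ be a root with $\b^2=\a^2$ and $(\a,\b)\ne0$. Exactly one of $\a\mp\b$ is a root, and (P4) gives $\pm(\a,\b)/\a^2\ge1/2$. Put $t=(f,f')$ and take $\b=e\pm f'$. Each of the numbers $(1\pm t)/(1+k)$ is then zero or at least $1/2$. This forces $k=3$ and $t=\pm1$. But then $\b=f'-f_1$ gives $|(\a,\b)/\a^2|=1/4$, a contradiction.

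Suppose finally that $f'\ne\pm f_1$ is not orthogonal to $f_1$. By Lemma \ref{short}(b) we may assume $(f',f_1)=1$. Then $e+f_1$ and $\nu=f'-f_1$ are the short roots of a $B_2$. The same lemma gives $(\a,\nu^\vee)=\pm1$. The element $s_\nu f=f\mp\nu$ of $F$ has square $k$ and is orthogonal to $f_1$. By the previous paragraph it equals $-f$. So $4k=\nu^2=2$, a contradiction. This proves (b).
\end{proof}

\begin{prop}\label{typeBC}
The configuration is a translate of $BC(n-1,1)$.
\end{prop}

\begin{proof}
Take $e,F,f$ from Lemma \ref{grading}, and let $f'\in F\setminus\{\pm f\}$ have square $k'$. The roots $e+f$ and $e+f'$ have scalar product $1$. Neither their sum nor their half-sum is a root, so $f-f'$ is one. The three squares are $1+k$, $1+k'$, $k+k'$. Their sum is not zero, since $k$ and $k'$ are odd. If $k'=k$, then (P4) gives $1/k\in\Z$. So $k'=1$ by (P3). Since $2f-f'\notin F$, property (P4) for $e+f$ and $f-f'$ gives $k\in\Z$, and their plane has type $\mathsf A$. Thus $m_{e+f'}=\langle k\rangle\ge2$, and $e+f'$ is reflective.

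Let $f''\in F\setminus\{\pm f,\pm f'\}$. The roots $e\pm f''$ have the same square $2$ as $e+f'$, so the integers $1\pm(f',f'')$ are at most $1$. Hence $f'\perp f''$. So $e$ and the elements of $F$, taken up to sign, form an orthogonal basis $e_1,\dots,e_n$ with squares $(1,\dots,1,k)$. By (P2) and the consequence of (a), the directions are all $e_i\pm e_j$ and some of the $e_i$.

Apply Theorem \ref{rank2} to the planes spanned by $e_i\pm e_j$ and $e_j\pm e_l$, with distinct $i,j,l$. The polar values of all $e_i\pm e_j$ are cosets of one group $\G$, with the required multiplicities. Choose the origin on polar hyperplanes for $e_1+e_n$ and for all $e_i-e_n$. Then all these cosets equal $\G$. Theorem \ref{rank2} for the planes spanned by $e_i$ and $e_n$ gives the remaining hyperplanes and the relation between $l_\eta$ and $m_\eta$.
\end{proof}

Theorem \ref{rank2}, the case without deformed planes, and Propositions \ref{typeA} and \ref{typeBC} prove Theorem \ref{main}.

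\begin{remark}\label{refl}
For a reflection configuration, $\Sigma$ is a root system. Put the origin on one hyperplane for each simple root. Then the Weyl group $W$ preserves the configuration. Let $T$ be the group of translations in the span of $\Sigma$ which preserve it. The configuration consists of mirrors of $W\ltimes T$, with non-negative multiplicities constant on orbits. The polar values of $\a$ lie in $\frac12P_\a$. In the trigonometric case we therefore get the mirrors of an affine Weyl group \cite[VI, \S2]{B}, that is, the operator of a root system, possibly $BC_n$. The elliptic case includes the Inozemtsev operators and the twisted Calogero--Moser operators.
\end{remark}

\section{Configurations with a Baker--Akhiezer function}

Let the potential \eqref{L} be trigonometric. Consider eigenfunctions
\begin{equation}\label{BA}
\psi(\lambda,x)=P(\lambda,x)e^{(\lambda,x)},\qquad L\psi=\lambda^2\psi,
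\end{equation}
where $P$ is a non-zero polynomial in $\lambda\in V$ with meromorphic coefficients. The locus conditions are necessary \cite{CFV99} and sufficient \cite{Ch98,Ch08} for such a function to exist.

In \cite{F} the Baker--Akhiezer function is defined by conditions in the spectral variable, for a set $A$ of non-collinear vectors with multiplicities $m_\a$. It is shown there (Proposition 2 and Section 6) that such a function satisfies \eqref{BA} for
\[
u=\sum_{\a\in A}\frac{m_\a(m_\a+1)\a^2}{\sinh^2(\a,x)},
\]
and hence that the locus conditions hold. For this potential and $\omega=\pi i$ we have $\Sigma=A\cup(-A)$, and no root is split. This excludes $AG_2$ and forces $l_\eta,m_\eta$ to be independent of $\eta$. Theorem \ref{main} therefore gives the following result.

\begin{theorem}
A trigonometric operator \eqref{L} whose poles form an irreducible configuration of rank at least two has an eigenfunction \eqref{BA} if and only if, after a translation, it is the operator of a root system with invariant integer multiplicities, or of one of the configurations $A_{n,1}(k)$, $A_{n,2}(k)$, $BC(n-1,1)$, $AG_2$.

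If a set of non-collinear vectors admits a Baker--Akhiezer function in the sense of \cite{F}, then each of its irreducible components is, up to signs and scale, a reduced root system with invariant multiplicities, $A_{n,1}(k)$, $A_{n,2}(k)$ or $C_n(l,m)$.
\end{theorem}

\end{document}
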